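% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\def\vol{\hbox{\rm vol}}
\def\Ric{\hbox{\rm Ric}}
\def\Rm{\hbox{\rm Rm}}
\def\inj{\hbox{\rm inj}}
\def\Tr{\hbox{\rm Tr}}
\def\tr{\hbox{\rm tr}}
\NoRunningHeads
\magnification=\magstep1
\document
\topmatter
\title
Determinants of Laplacians and Degenerations of Einstein Four-Manifolds
\endtitle
\endtopmatter

\beginsection
$\S1$. Introduction

\par
Wolpert ([Wo]) showed that the regularized determinant of the Laplacian of a closed hyperbolic surface tends to zero when the surface degenerates. Thus the {\it height} $-\log\det\Delta$ is a proper function on the moduli space, a fact used in the compactness theorem of Osgood-Phillips-Sarnak ([O-P-S]). The height is also proper on flat tori of unit volume ([Ch]). In dimension four, the role of constant curvature metrics is played by Einstein metrics. These degenerate by concentration of curvature and by collapsing, possibly at many scales at once ([An2], [C-T], [S-Z]). One may ask whether a determinant detects every such degeneration.
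\par
We know of no printed formulation of this question for general Einstein manifolds. For $K3$ surfaces, the determinant of the Ricci-flat metric has been studied as a function on the moduli space since Jorgenson-Todorov ([J-T]) and Borcherds ([Bo, Example 15.2]); see also [M-Y]. Even there, we have found no proof in the literature that it is bounded, or that it vanishes at infinity. In this paper we answer the question for all closed oriented four-manifolds, with the optimal rate in terms of curvature.
\par
Let $M$ be a closed connected oriented $4$-manifold. Let $\Cal E(M)$ be the space of Einstein metrics of unit volume on $M$ modulo diffeomorphisms, with the $C^{\infty}$-topology. We denote by $\Delta_{p}$ the Hodge Laplacian on $p$-forms and by $\zeta_{p}(s)$ the zeta function of its nonzero eigenvalues. Put
$$
h_{p}(g):=-\log\det\Delta_{p}=\zeta_{p}'(0).
\tag 1.1
$$
By the Hodge decomposition, the determinant of the Laplacian on the whole exterior algebra is $(\det\Delta_{1})^{4}$, just as it is $(\det\Delta_{0})^{4}$ on a surface. For $x\in M$, let $\rho(x)$ be the largest $r\leq1$ such that $|\Rm|\leq r^{-2}$ on $B(x,r)$ and $\inj(x)\geq r$.

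\proclaim{Theorem 1.1 (Theorem 6.1, Corollary 6.1)}
\flushpar{$(1)$}
There exist $c,C>0$, depending only on upper bounds for $\chi(M)$ and $b_{1}(M)$, such that every $g\in\Cal E(M)$ satisfies
$$
h_{1}(g)\geq c\int_{M}\rho^{-4}\,dv-C.
$$
\flushpar{$(2)$}
For every $\epsilon>0$, one has $\det\Delta_{1}\leq C_{\epsilon}\,(1+\max|\Rm|)^{-\frac{7}{240}+\epsilon}$ on $\Cal E(M)$.
\flushpar{$(3)$}
$h_{1}$ is bounded below and proper on $\Cal E(M)$. In particular, the determinant of the Hodge Laplacian attains its maximum on each connected component of $\Cal E(M)$.
\endproclaim

No assumption is made on the sign of the Einstein constant, the diameter or the holonomy. For K\"ahler metrics, the Laplacian on functions is enough.

\proclaim{Theorem 1.2 (Theorem 6.1, Corollary 6.1)}
On the subset of $\Cal E(M)$ consisting of K\"ahler-Einstein metrics, Theorem $1.1$ also holds for $h_{0}$ and $\Delta_{0}$, with $7/480$ in place of $7/240$.
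\endproclaim

Every Einstein metric on the $K3$ manifold is Ricci-flat and K\"ahler ([Hi]). In this case the lower bound has the correct order in all degenerations.

\proclaim{Theorem 1.3 (Theorems 7.1, 7.2)}
\flushpar{$(1)$}
There exist absolute constants $c,C>0$ such that every Ricci-flat $K3$ surface $M$ of unit volume satisfies
$$
c\int_{M}\rho^{-4}\,dv-C\leq-\log\det\Delta_{0}\leq C\int_{M}\rho^{-4}\,dv.
$$
\flushpar{$(2)$}
The exponent $7/480$ is optimal for $K3$ surfaces, and the exponent $7/240$ is optimal for Enriques surfaces.
\endproclaim

The closest earlier results concern particular degenerations. Sher ([Sh]) computed the asymptotics of $\det\Delta_{0}$ when one fixed asymptotically conic manifold is shrunk to a cone point. Yoshikawa ([Yo]) computed those of the equivariant analytic torsion of a $K3$ surface acquiring a node. As in [Yo, $\S5.2$], we express a logarithmic divergence as an average over scales of heat kernel integrals on flat cones. Our selection of scales follows the pigeonhole method of Cheeger-Naber ([C-N]), and rests on the $\epsilon$-regularity theorem of Cheeger-Tian ([C-T]). For control of short geodesics by the whole spectrum in dimension three, see Li-Wu-Zhou ([L-W-Z]).
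\par
The main difficulty in Theorem 1.1 is that the possible bubbles are unknown. The conjectural classification of Ricci-flat ALE spaces ([B-K-N]) is open, and the case of a group of order two was settled only recently by Yan ([Ya]). We avoid it because the energy of a bubble enters the heat trace on $1$-forms with a negative coefficient. Hence only a {\it lower} bound for this energy is needed, and topology provides one. For functions the sign is opposite, and we do not prove Theorem 1.2 for non-K\"ahler metrics.
\par
The paper is organized as follows. In $\S2$, we collect estimates for heat kernels. In $\S3$, we introduce a local density for the height and show that collapsing makes it large and positive. In $\S4$, we reduce the problem to flat cones. Their contribution is estimated in $\S5$. Theorems 1.1 and 1.2 are proved in $\S6$, and Theorem 1.3 in $\S7$.

\beginsection
$\S2$. Einstein Metrics and Heat Kernels

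\subsubhead
\bf{2.1 Curvature Scale and Injectivity Radius}\rm
\endsubsubhead
Let $(M,g)$ be a closed connected oriented $4$-manifold with $\Ric=\lambda g$ and $\vol(M)=1$. Put
$$
e:=\frac{|\Rm|^{2}}{32\pi^{2}},\quad
|\Rm|^{2}=\sum R_{ijkl}^{2},\quad
E(U):=\int_{U}e\,dv.
\tag 2.1
$$
Since $g$ is Einstein, $e$ is the Gauss-Bonnet integrand and $E(M)=\chi(M)$. As $\lambda^{2}\leq|\Rm|^{2}$ pointwise, $\lambda$ is bounded in terms of $\chi(M)$.
\par
We fix upper bounds for $\chi(M)$ and $b_{1}(M)$. The letters $c,C$ denote positive constants depending only on these bounds, and may change from line to line. In arguments by contradiction, $M$ may vary subject to the bounds. Set
$$
\ell(x):=\sup\{r\in(0,1];\,|\Rm|\leq r^{-2}\hbox{ on }B(x,r)\},\quad
\rho(x)=\min\{\ell(x),\inj(x)\}.
\tag 2.2
$$
Then $\ell$ is $1$-Lipschitz, $\rho$ is continuous, and
$$
\ell_{0}:=\min_{M}\ell=\min\{1,(\max|\Rm|)^{-1/2}\}.
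\tag 2.3
$$

\proclaim{Lemma 2.1}
\flushpar{$(1)$}
On $B:=B(x,\rho(x)/2)$, one has $c\,\rho(x)\leq\rho\leq C\,\rho(x)$. Moreover, $\vol(B)\geq c\,\rho(x)^{4}$ and $\int_{B}\rho^{-4}dv\geq c$.
\flushpar{$(2)$}
An upper bound for $\int_{M}\rho^{-4}dv$ gives a positive lower bound for $\min\rho$.
\endproclaim

\demo{Proof}
(1) The volume bound follows from Rauch comparison. The lower bound for $\rho$ follows from the injectivity radius estimate of [C-G-T, $\S4$]. If $y\in B$ and $\rho(y)>\rho(x)$, then $x\in B(y,\rho(y)/2)$, so that $\rho(x)\geq c\,\rho(y)$. This is the upper bound.
\par
(2) Since $\vol(M)=1$, we have $(\max\rho)^{-4}\leq\int_{M}\rho^{-4}dv$. For a large constant $K$, choose points at which $\rho$ takes the values $K^{-j}\max\rho$, for all $j\geq0$ such that this number is at least $\min\rho$. By (1), the corresponding balls are disjoint and each contributes at least $c$ to the integral. This bounds the number of such $j$.\qed
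\enddemo

\subsubhead
\bf{2.2 Heat Kernels and Flat Limits}\rm
\endsubsubhead
From now on $p\in\{0,1\}$. In this subsection the volume is not normalized. Let $K_{p}(t,y,x)$ be the heat kernel of $\Delta_{p}$, and put $k_{p}(t,x):=\tr\,K_{p}(t,x,x)\geq0$. Since $\Delta_{1}=\nabla^{*}\nabla+\lambda$, the maximum principle gives
$$
\|e^{-t\Delta_{p}}\|_{L^{\infty}\to L^{\infty}}\leq e^{|\lambda|t}.
\tag 2.4
$$
As $t\to0$, one has $k_{p}(t,x)=W_{p}(t)+a_{p}(x)+O(t)$, where
$$
W_{p}(t)=\frac{n_{p}+m_{p}\lambda t}{(4\pi t)^{2}},\quad
a_{p}=\alpha_{p}\,e+\alpha_{p}'\lambda^{2},\quad
\alpha_{0}=\frac{1}{90},\quad\alpha_{1}=-\frac{11}{90}.
\tag 2.5
$$
Here $n_{0}=1$, $n_{1}=4$, and $m_{p},\alpha_{p}'$ are universal constants. Indeed, up to a multiple of $\lambda^{2}$, Gilkey's formula ([Gi, $\S4.1$]) reads
$$
a_{p}=\frac{1}{360(4\pi)^{2}}\,\tr\Bigl(2|\Rm|^{2}+30\sum F_{ij}F_{ij}\Bigr),
$$
where $F$ is the curvature of $\Lambda^{p}$. For $p=1$, one has $\tr\sum F_{ij}F_{ij}=-|\Rm|^{2}$. Note that $|a_{p}|\leq C|\Rm|^{2}$.

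\proclaim{Lemma 2.2}
Suppose that $|\Rm|\leq s^{-2}$ on $B(x,s)$ and $\inj(x)\geq s$. Then, for $0<t\leq s^{2}$,
$$
|k_{p}(t,x)-W_{p}(t)-a_{p}(x)|\leq C\,t\,s^{-6}.
$$
\endproclaim

\demo{Proof}
By scaling, assume $s=1$. Then $|\lambda|\leq1$. By elliptic regularity for Einstein metrics, all derivatives of $g$ in normal coordinates are bounded on $B(x,1/2)$. Let
$$
Q(t,y)=\varphi(y)\,(4\pi t)^{-2}e^{-d(x,y)^{2}/4t}\sum_{j=0}^{4}t^{j}u_{j}(y)
$$
be the usual parametrix with pole $x$. Here $\varphi$ is a radial cut-off function, supported in $B(x,1/2)$ and equal to $1$ on $B(x,1/4)$. Then $|(\partial_{t}+\Delta_{p})Q|\leq C\,t^{2}$. By Duhamel's formula and (2.4),
$$
\sup_{y\in M}|K_{p}(t,y,x)-Q(t,y)|\leq C\,t^{3}\quad(0<t\leq1).
\tag 2.6
$$
Putting $y=x$, we get the assertion.\qed
\enddemo

\proclaim{Definition 2.1}
A sequence $(M_{i},g_{i},x_{i})$ of pointed closed Einstein manifolds has the flat limit $(G,x)$ if it converges to $(\Bbb R^{4}/G,x)$ in the pointed Gromov-Hausdorff sense, and one of the following holds.
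\flushpar{$(a)$}
$G$ is a discrete group of orientation preserving isometries acting freely on $\Bbb R^{4}$, and the convergence is smooth.
\flushpar{$(b)$}
$G\subset SO(4)$ is finite and acts freely on $S^{3}$, $x\not=0$, and the convergence is smooth away from the vertex.
\endproclaim

For an isometry $\gamma$ of $\Bbb R^{4}$, put $w_{0}(\gamma)=1$ and let $w_{1}(\gamma)$ be the trace of its linear part.

\proclaim{Lemma 2.3}
If $(M_{i},g_{i},x_{i})$ has the flat limit $(G,x)$, then for every $t>0$,
$$
k_{p}(t,x_{i})\longrightarrow(4\pi t)^{-2}\sum_{\gamma\in G}w_{p}(\gamma)\,e^{-|x-\gamma x|^{2}/4t}.
$$
\endproclaim

\demo{Proof}
The hypothesis of Lemma 2.2 holds at $x_{i}$ with $s$ independent of $i$. By (2.4) and (2.6), the kernels $K_{p}(t,\cdot,x_{i})$ are uniformly bounded on $M_{i}$ for $t$ in a compact subset of $(0,\infty)$. By parabolic regularity, any subsequence has a further subsequence converging smoothly to a solution $u$ of the heat equation, away from the vertex in case (b).
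\par
Let $u'$ be the heat kernel of $\Bbb R^{4}/G$ with pole $x$, obtained by summing the Euclidean kernel over $G$. By (2.6), $u-u'$ is bounded on finite time intervals and tends to $0$ uniformly as $t\to0$. Lift it to $\Bbb R^{4}$, where its components solve the scalar heat equation. In case (b) the origin is a removable singularity, because the solution is bounded. Uniqueness of bounded solutions gives $u=u'$.\qed
\enddemo

\beginsection
$\S3$. A Local Density for the Height

\par
We return to metrics of unit volume. Define
$$
L_{p}(x):=\int_{0}^{\ell(x)^{2}}\bigl(k_{p}(t,x)-W_{p}(t)-a_{p}(x)\bigr)\frac{dt}{t}
+\int_{\ell(x)^{2}}^{1}\bigl(k_{p}(t,x)-W_{p}(t)\bigr)\frac{dt}{t}.
\tag 3.1
$$
Splitting the Mellin transform of the heat trace at $t=1$, we get
$$
\aligned
h_{p}&=\int_{M}L_{p}\,dv-2\int_{M}a_{p}\log\frac{1}{\ell}\,dv+T_{p}+O(1),\\
T_{p}&:=\int_{1}^{\infty}\bigl(\Tr\,e^{-t\Delta_{p}}-b_{p}(M)\bigr)\frac{dt}{t}\geq0.
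\endaligned
\tag 3.2
$$
The term $O(1)$ is a universal linear combination of $1$, $\lambda$, $\lambda^{2}$, $\chi(M)$ and $b_{p}(M)$.

\proclaim{Lemma 3.1}
Let $g_{i}$ have unit volume, and let $r_{i}\to0$. If $(M_{i},r_{i}^{-2}g_{i},x_{i})$ has the flat limit $(G,x)$, then
$$
\liminf_{i\to\infty}r_{i}^{4}L_{p}(x_{i})\geq
\frac{1}{\pi^{2}}\sum_{\gamma\not=1}\frac{w_{p}(\gamma)}{|x-\gamma x|^{4}}.
$$
In case $(a)$ of Definition $2.1$, all terms are nonnegative, and the sum is positive unless $G=\{1\}$.
\endproclaim

\demo{Proof}
Suppose that we are in case (a) and $\gamma\not=1$. As $\gamma$ has no fixed point, its linear part in $SO(4)$ has the eigenvalue $1$. Thus $w_{1}(\gamma)=2+2\cos\theta\geq0$ for some angle $\theta$. If $w_{1}(\gamma)=0$, then $w_{1}(\gamma^{2})=4$, and $\gamma^{2}\not=1$ because $G$ is torsion free. This proves the last assertion.
\par
The number $r_{i}^{4}L_{p}(x_{i})$ is given by (3.1) for the rescaled metric, with $\ell(x)$ replaced by $\ell_{i}:=\ell(x_{i})/r_{i}$ and the upper limit $1$ replaced by $r_{i}^{-2}$. We compute in this metric. Choose $s>0$, independent of $i$, with $s\leq\ell_{i}$ and $s\leq\inj(x_{i})$.
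\par
On $(0,s^{2})$, Lemmas 2.2 and 2.3 allow dominated convergence. Since $a_{p}(x_{i})\to0$ and $|a_{p}(x_{i})|\leq C\,\ell_{i}^{-4}$, we have $a_{p}(x_{i})\log(\ell_{i}/s)\to0$. On $(s^{2},r_{i}^{-2})$, the integral of $W_{p}$ converges, and we apply Fatou's lemma to $k_{p}\geq0$. Therefore the lower limit is at least
$$
\int_{0}^{\infty}(4\pi t)^{-2}\sum_{\gamma\not=1}w_{p}(\gamma)\,e^{-|x-\gamma x|^{2}/4t}\,\frac{dt}{t}.
$$
The sum is finite or has nonnegative terms, so it may be integrated term by term.\qed
\enddemo

\proclaim{Proposition 3.1}
One has $L_{p}\geq c\,\rho^{-4}-C\,\ell^{-4}$ on $M$.
\endproclaim

\demo{Proof}
Use Lemma 2.2 for $t\leq\rho^{2}$ and $k_{p}\geq0$ for $t\geq\rho^{2}$. Since $|a_{p}|\log(\ell/\rho)\leq C\,\ell^{-4}\log(\ell/\rho)\leq C\,\rho^{-4}$, we get $L_{p}\geq-C\,\rho^{-4}$. It is therefore enough to find $\epsilon>0$ such that $L_{p}\geq\epsilon\,\rho^{-4}$ wherever $\rho\leq\epsilon\,\ell$.
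\par
If there is no such $\epsilon$, there exist $(M_{i},g_{i},x_{i})$ such that $r_{i}:=\rho(x_{i})$ satisfies
$$
r_{i}/\ell(x_{i})\to0,\qquad\limsup r_{i}^{4}L_{p}(x_{i})\leq0.
$$
For the metric $r_{i}^{-2}g_{i}$, the injectivity radius at $x_{i}$ is $1$, and the curvature tends to $0$ on balls about $x_{i}$ whose radii tend to infinity. By [C-G-T] and Cheeger-Gromov compactness, a subsequence has a flat limit $(G,x)$ of type (a); here we use that $M_{i}$ is oriented. For large $i$ there are no conjugate points within distance $2$ of $x_{i}$, so there is a geodesic loop of length $2$ at $x_{i}$. These loops subconverge to a geodesic loop at $x$. Hence $G\not=\{1\}$, which contradicts Lemma 3.1.\qed
\enddemo

\beginsection
$\S4$. Reduction to Flat Cones

\subsubhead
\bf{4.1 Points of Concentration}\rm
\endsubsubhead
The following theorem requires no lower bound for the volume of balls.

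\proclaim{Theorem 4.1 ([C-T, Theorem 0.8])}
There exist absolute constants $\epsilon_{0},C_{0}>0$ with the following property. If $B(x,r)$ is a ball in a complete Einstein $4$-manifold, $|\lambda|r^{2}\leq3$ and $E(B(x,r))\leq\epsilon_{0}$, then $|\Rm|\leq C_{0}r^{-2}$ on $B(x,r/2)$.
\endproclaim

Fix $A\geq4$ with $A^{2}\geq4C_{0}$. Fix $r_{*}\in(0,1/2]$ such that $|\lambda|(Ar_{*})^{2}\leq3$ for all the metrics under consideration. Then
$$
\ell(x)\leq r_{*}\quad\Longrightarrow\quad E(B(x,A\ell(x)))>\epsilon_{0}.
\tag 4.1
$$
Otherwise we would have $|\Rm|\leq(2\ell(x))^{-2}$ on $B(x,2\ell(x))$, contrary to (2.2).

\proclaim{Lemma 4.1}
There exists a set $P\subset\{\ell\leq r_{*}\}$ of at most $\chi(M)/\epsilon_{0}$ points with the following property. If $\ell(x)\leq r_{*}$, there exists $z\in P$ such that $\ell(z)\leq\ell(x)$ and $d(x,z)\leq2A\,\ell(x)$.
\endproclaim

\demo{Proof}
Having chosen $z_{1},\cdots,z_{j-1}$, let $z_{j}$ minimize $\ell$ on the compact set of points $x$ such that $\ell(x)\leq r_{*}$ and
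$$
d(x,z_{k})\geq A\,(\ell(x)+\ell(z_{k}))
\tag 4.2
$$
for all $k<j$. Stop when this set is empty. The balls $B(z_{j},A\ell(z_{j}))$ are disjoint, so (4.1) bounds the number of steps. Given $x$, let $k$ be the first index for which (4.2) fails. Then $x$ was a candidate at the $k$-th step. Thus $\ell(z_{k})\leq\ell(x)$, and $z=z_{k}$ is as required.\qed
\enddemo

By Lemma 4.1 and Bishop's inequality, $\vol\{\ell\leq r\}\leq C\,r^{4}$ for every $r>0$. Consequently,
$$
\int_{M}\log\frac{1}{\ell}\,dv\leq C,\qquad
\int_{M}\ell^{-4}\,dv\leq C\Bigl(1+\log\frac{1}{\ell_{0}}\Bigr).
\tag 4.3
$$

\subsubhead
\bf{4.2 Good Scales}\rm
\endsubsubhead
Fix a continuous function $\psi$ which is positive on $(1,2)$, vanishes elsewhere, and satisfies $\int_{0}^{\infty}\psi(s)\,ds/s=1$. For $0<r<1$, put
$$
F_{p}(r):=\int_{M}\psi(\ell/r)\,L_{p}\,dv-2\alpha_{p}\,E(\{\ell<r\}).
\tag 4.4
$$
By (2.5), (3.2), (4.3) and Fubini's theorem,
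$$
h_{p}=\int_{\ell_{0}/2}^{1}F_{p}(r)\,\frac{dr}{r}+T_{p}+O(1).
\tag 4.5
$$
Proposition 3.1 and the bound for $\vol\{\ell\leq2r\}$ give
$$
F_{p}(r)\geq-C\qquad(0<r<1).
\tag 4.6
$$
For $z\in P$, let $v_{z}(r)$ be the volume of $B(z,r)$ divided by that of an $r$-ball in the simply connected space form of Ricci curvature $-|\lambda|$. By the Bishop-Gromov inequality, $v_{z}$ is nonincreasing with values in $(0,1]$.

\proclaim{Definition 4.1}
Let $0<\delta<1/2$. A number $r\in(0,1)$ is $\delta$-good if, for all $z,z'\in P$,
\flushpar{$(1)$}
the interval $[\delta r,r/\delta]$ contains none of $1$, $\ell(z)$, $d(z,z')$;
\flushpar{$(2)$}
$v_{z}(\delta r)-v_{z}(r/\delta)\leq\delta$.
\endproclaim

\proclaim{Lemma 4.2}
The set of $r\in(0,1)$ which are not $\delta$-good has measure at most $C\,\delta^{-1}\log(1/\delta)$ with respect to $dr/r$.
\endproclaim

\demo{Proof}
Each of the boundedly many numbers in (1) excludes a set of measure at most $2\log(1/\delta)$. For (2), apply Chebyshev's inequality to
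$$
\int_{0}^{\infty}\bigl(v_{z}(\delta r)-v_{z}(r/\delta)\bigr)\frac{dr}{r}\leq2\log\frac{1}{\delta}.\qed
$$
\enddemo

\subsubhead
\bf{4.3 Limits at Good Scales}\rm
\endsubsubhead
For a finite group $\Gamma\subset SO(4)$ acting freely on $S^{3}$, put
$$
\sigma_{p}(\Gamma):=\frac{1}{|\Gamma|}\sum_{\gamma\not=1}\frac{w_{p}(\gamma)}{\det(1-\gamma)}.
\tag 4.7
$$

\proclaim{Proposition 4.1}
Let $\delta_{i}\to0$, and let $r_{i}>\ell_{0}(g_{i})$ be $\delta_{i}$-good for $(M_{i},g_{i})$. After passing to a subsequence, there exist points $z_{i}^{1},\cdots,z_{i}^{m}$ $(m\geq1)$, whose mutual distances in $r_{i}^{-2}g_{i}$ tend to infinity, and a decomposition $F_{p}(r_{i})=\sum_{j}F_{p,i}^{j}$. For each $j$, one of the following holds.
\flushpar{$(1)$}
$v_{z_{i}^{j}}(r_{i})\to0$ and $F_{p,i}^{j}\to+\infty$.
\flushpar{$(2)$}
$(M_{i},r_{i}^{-2}g_{i},z_{i}^{j})$ converges to a flat cone $(\Bbb R^{4}/\Gamma,0)$, smoothly away from the vertex. The unit sphere $S^{3}/\Gamma$ corresponds to the boundary of a compact domain $\Omega_{i}\ni z_{i}^{j}$. The energy $E(\Omega_{i})$ converges to a number $E_{*}>0$, and
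$$
\liminf_{i\to\infty}F_{p,i}^{j}\geq2\,\bigl(\sigma_{p}(\Gamma)-\alpha_{p}E_{*}\bigr).
$$
\endproclaim

\demo{Proof}
We use the metric $r_{i}^{-2}g_{i}$, and write $\ell,\rho,L_{p}$ for $\ell/r_{i}$, $\rho/r_{i}$, $r_{i}^{4}L_{p}$. Since $r_{i}<\delta_{i}$, the Einstein constant tends to $0$, while the volume and the diameter tend to infinity.
\par
Every $z\in P$ satisfies $\ell(z)<\delta_{i}$ or $\ell(z)>1/\delta_{i}$. By Lemma 4.1 and the assumption $r_{i}>\ell_{0}(g_{i})$, there are points of the first kind for large $i$. They form clusters of diameter less than $\delta_{i}$, at mutual distances greater than $1/\delta_{i}$. Choose one point $z_{i}^{j}$ in each cluster. We may assume that their number $m$ is constant.
\par
By Lemma 4.1, $\{\ell\leq2\}$ is covered by the disjoint balls $B(z_{i}^{j},4A+1)$. Let $F_{p,i}^{j}$ be the contribution of the $j$-th ball to (4.4). Fix $j$ and write $z_{i}=z_{i}^{j}$. For fixed $R$ and large $i$, Lemma 4.1 and the Lipschitz property of $\ell$ give
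$$
\frac{d(x,z_{i})-\delta_{i}}{2A}\leq\ell(x)\leq d(x,z_{i})+\delta_{i}
\qquad(x\in B(z_{i},R)).
\tag 4.8
$$
We may assume that $v_{z_{i}}(r_{i})$ converges to some $v\in[0,1]$. By Definition 4.1 (2),
$$
\vol\,B(z_{i},s)\to v\,\pi^{2}s^{4}/2\qquad\hbox{for every }s>0.
\tag 4.9
$$
\par{\bf Case (1)}
Suppose $v=0$. By (4.9) and Lemma 2.1 (1), $\rho\to0$ uniformly on $B(z_{i},4A+1)$. By (4.8), there exists $y_{i}\in B(z_{i},4A)$ with $\ell(y_{i})=3/2$. On $B(y_{i},1/4)$ we have $\psi(\ell)\geq c$. Along a minimizing geodesic of length $1/8$ from $y_{i}$, we can place disjoint balls $B(y,\rho(y)/2)$ whose number tends to infinity. Lemma 2.1 (1) then gives
$$
\int_{B(y_{i},1/4)}\rho^{-4}\,dv\to\infty.
$$
Since the energy is bounded, Proposition 3.1 yields $F_{p,i}^{j}\to+\infty$.
\par{\bf Case (2)}
Suppose $v>0$. By (4.9) and the theorem of Cheeger-Colding that a volume cone is a metric cone ([C-C]), a subsequence converges to a metric cone with connected cross section. By (4.8), (4.9) and [C-G-T], the convergence is smooth away from the vertex. The cross section is an Einstein $3$-manifold with Einstein constant $2$, hence is $S^{3}/\Gamma$ (cf. [C-N, $\S8$]).
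\par
The curvature therefore tends to $0$ on compact sets away from the vertex. Together with (4.8), this implies that $\ell$ converges to $|x|$. It also implies
$$
E(\{\ell<1\}\cap B(z_{i},4A+1))=E(\Omega_{i})+o(1).
$$
We may assume $E(\Omega_{i})\to E_{*}$. Then $E_{*}\geq\epsilon_{0}$ by (4.1).
\par
By Proposition 3.1, $L_{p}\geq-C$ where $\psi(\ell)\not=0$. Fatou's lemma and Lemma 3.1 give
$$
\liminf_{i\to\infty}\int_{B(z_{i},4A+1)}\psi(\ell)\,L_{p}\,dv
\geq\frac{1}{\pi^{2}|\Gamma|}\sum_{\gamma\not=1}w_{p}(\gamma)
\int_{\Bbb R^{4}}\frac{\psi(|x|)}{|x-\gamma x|^{4}}\,dx.
$$
For $B\in GL(4,\Bbb R)$, integrating $e^{-|Bx|^{2}}$ in polar coordinates shows that $\int_{S^{3}}|B\theta|^{-4}d\theta=2\pi^{2}/|\det B|$. Thus the right hand side equals $2\sigma_{p}(\Gamma)$.\qed
\enddemo

\beginsection
$\S5$. The Contribution of a Flat Cone

\subsubhead
\bf{5.1 Topology of the Enclosed Domain}\rm
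\endsubsubhead
In this section, $\Gamma$, $\Omega_{i}$, $E_{*}$ are as in Proposition 4.1 (2), and $N:=|\Gamma|$. We keep the rescaled metrics.

\proclaim{Lemma 5.1}
For large $i$, one has $E_{*}=1+b_{2}(\Omega_{i})-1/N$. If $b_{2}(\Omega_{i})=0$, the order of $\Gamma/[\Gamma,\Gamma]$ is a square.
\endproclaim

\demo{Proof}
The boundary term in the Gauss-Bonnet formula for $\Omega_{i}$ converges to $1/N$. Thus $E_{*}=\chi(\Omega_{i})-1/N$ for large $i$.
\par
We show $b_{1}(\Omega_{i})=0$ by Anderson's packing argument ([An1]). Since $\partial\Omega_{i}$ is connected and has finite fundamental group, a nonzero homomorphism $\pi_{1}(\Omega_{i})\to\Bbb Z$ extends to $\pi_{1}(M_{i})$. Fix a small $s>0$. For large $i$, $\Omega_{i}$ deformation retracts onto a subset of $B(z_{i},s)$. Every loop in this ball is freely homotopic to a product of loops at $z_{i}$ of length at most $3s$. Hence one such loop $\gamma$ has infinite order in $\pi_{1}(M_{i})$.
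\par
In the universal cover, intersect the Dirichlet domain of a lift $\tilde z_{i}$ with $B(\tilde z_{i},1)$. This set has volume $\pi^{2}/(2N)+o(1)$. Its translates by $\gamma^{k}$, $0\leq k\leq1/(3s)$, have disjoint interiors and lie in $B(\tilde z_{i},2)$. For small $s$, this contradicts Bishop's inequality.
\par
Thus $b_{1}(\Omega_{i})=0$, and $b_{3}(\Omega_{i})=0$ by duality. This proves the formula. If $b_{2}(\Omega_{i})=0$, then $S^{3}/\Gamma$ bounds a rational homology ball, so the order of $H_{1}(S^{3}/\Gamma,\Bbb Z)$ is a square.\qed
\enddemo

\subsubhead
\bf{5.2 The Laplacian on $\pmb{1}$-Forms}\rm
\endsubsubhead
For $\gamma\in\Gamma\backslash\{1\}$ with rotation angles $2a$ and $2b$, put
$$
q(\gamma):=\frac{\det(1+\gamma)}{\det(1-\gamma)}=\cot^{2}a\,\cot^{2}b.
$$
Since $\det(1+\gamma)-\det(1-\gamma)=4\,\tr\,\gamma$ on $SO(4)$, we get
$$
\sigma_{1}(\Gamma)=\frac{1}{4N}\sum_{\gamma\not=1}(q(\gamma)-1).
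\tag 5.1
$$

\proclaim{Proposition 5.1}
One has $D:=\sigma_{1}(\Gamma)+\frac{11}{90}E_{*}\geq\frac{7}{240}$.
\endproclaim

\demo{Proof}
Write $b_{2}=b_{2}(\Omega_{i})$. If $N=1$, then $E_{*}$ is a positive integer and $D\geq11/90$.
\par{\bf Case (1)}
Suppose that $N$ is even. An involution acting freely on $S^{3}$ equals $-1$, so $-1\in\Gamma$. For $\gamma\not=\pm1$, we have $q(\gamma)q(-\gamma)=1$ and hence $q(\gamma)+q(-\gamma)\geq2$. By (5.1), $\sigma_{1}(\Gamma)\geq-1/(4N)$. If $N\geq4$, Lemma 5.1 gives
$$
D\geq-\frac{1}{16}+\frac{11}{90}\cdot\frac{3}{4}=\frac{7}{240}.
$$
If $N=2$, it gives $b_{2}\geq1$. Then $D\geq-\frac{1}{8}+\frac{11}{90}\cdot\frac{3}{2}=\frac{7}{120}$.
\par{\bf Case (2)}
Suppose that $N\geq3$ is odd. Then $\Gamma$ embeds in $SO(3)\times SO(3)$ with cyclic projections, so it is abelian. As it acts freely, it is cyclic. It is generated by a rotation with angles $2\pi/N$ and $2\pi m/N$, where $m$ is prime to $N$. Hence
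$$
\prod_{\gamma\not=1}\det(1-\gamma)=N^{4},\qquad
\prod_{\gamma\not=1}\det(1+\gamma)=1.
$$
Let $\bar q$ be the mean of $q$ over $\Gamma\backslash\{1\}$. The arithmetic-geometric mean inequality gives $\bar q\geq N^{-4/(N-1)}$. Thus $\bar q\geq1/9$ for $N=3$, and $\bar q\geq1/5$ for $N\geq5$.
\par
Assume $b_{2}\geq1$. By (5.1) and Lemma 5.1,
$$
D\geq\Bigl(1-\frac{1}{N}\Bigr)\Bigl(\frac{\bar q}{4}-\frac{1}{180}\Bigr)+\frac{11}{90N}.
$$
This is at least $1/18$ for $N=3$, and at least $2/45$ for $N\geq5$. Both numbers exceed $7/240$.
\par
Assume $b_{2}=0$, so that $N$ is an odd square. It is enough to prove $\bar q\geq1$, for then $D\geq\frac{11}{90}\cdot\frac{8}{9}$. We use $q(\gamma)=q(\gamma^{-1})$.
\par
If $N=9$, then $m\equiv\pm1,\pm2,\pm4$. Either the generator or its square satisfies $q\geq\cot^{2}(\pi/9)\cot^{2}(2\pi/9)>10$, and so $\bar q\geq1$.
\par
Let $N\geq25$. By Minkowski's theorem, there exists $(k,l)\in\Bbb Z^{2}\backslash\{0\}$ with $l\equiv mk$ modulo $N$ and $|k|+|l|\leq\sqrt{2N}$. Neither $k$ nor $l$ is divisible by $N$. For $a,b>0$ with $a+b\leq\pi/2$,
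$$
\cot a\,\cot b=\frac{\cos(a-b)+\cos(a+b)}{\cos(a-b)-\cos(a+b)}\geq\cot^{2}\frac{a+b}{2}.
$$
Since $x\cot x\geq0.9$ for $0<x\leq0.45$, the $k$-th power of the generator satisfies
$$
q\geq\cot^{4}\bigl(\pi/\sqrt{2N}\bigr)\geq N^{2}/40.
$$
Hence $\sum_{\gamma\not=1}q(\gamma)\geq N^{2}/20>N$.\qed
\enddemo

\subsubhead
\bf{5.3 The Scalar Laplacian of a K\"ahler Metric}\rm
\endsubsubhead
Here we need an upper bound for $E_{*}$. It comes from the following theorem of Lisca and Ohta-Ono.

\proclaim{Theorem 5.1 ([Li], [O-O])}
Let $\Omega$ be a weak symplectic filling of a closed connected contact $3$-manifold which admits a metric of positive scalar curvature. Then $b_{2}^{+}(\Omega)=0$.
\endproclaim

\proclaim{Proposition 5.2}
If the metrics $g_{i}$ are K\"ahler, then $N\geq2$, $E_{*}\leq48\,\sigma_{0}(\Gamma)$, and
$$
\sigma_{0}(\Gamma)-\frac{1}{90}E_{*}\geq\frac{7}{480}.
$$
If moreover $N=2$, then $E_{*}=3/2$ and equality holds.
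\endproclaim

\demo{Proof}
Use the complex orientation. For large $i$, $\partial\Omega_{i}$ is strictly convex and hence strictly pseudoconvex. The K\"ahler form makes $\Omega_{i}$ a weak symplectic filling of its boundary. The intersection form is nondegenerate, since $S^{3}/\Gamma$ is a rational homology sphere. By Theorem 5.1 and Lemma 5.1, the signature of $\Omega_{i}$ is
$$
-b_{2}(\Omega_{i})=-E_{*}+1-1/N.
$$
The norm of the self-dual Weyl tensor of a K\"ahler surface is a fixed multiple of the absolute value of the scalar curvature. So both tend to $0$ in $L^{2}(\Omega_{i})$, and the integral of the signature form over $\Omega_{i}$ tends to $-\frac{2}{3}E_{*}$.
\par
After a change tending to $0$ in $C^{2}$, the metric is exactly the flat cone near $\partial\Omega_{i}$, and thus conformal to a product there. By the Atiyah-Patodi-Singer theorem ([A-P-S]), the signature is $-\frac{2}{3}E_{*}-\eta$. Here $\eta$ is the eta invariant of $S^{3}/\Gamma$, equal up to sign to $N^{-1}\sum_{\gamma\not=1}\cot a\cot b$. Comparing the two expressions, we get
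$$
E_{*}=3\Bigl(1-\frac{1}{N}\Bigr)+3\eta
\leq\frac{3}{N}\sum_{\gamma\not=1}\bigl(1+|\cot a\cot b|\bigr).
\tag 5.2
$$
As $E_{*}>0$, we have $N\geq2$. Since
$$
1+|\cot a\cot b|\leq(1+\cot^{2}a)(1+\cot^{2}b)=\frac{16}{\det(1-\gamma)},
$$
(5.2) gives $E_{*}\leq48\,\sigma_{0}(\Gamma)$. Finally, $\det(1-\gamma)\leq16$ implies $\sigma_{0}(\Gamma)\geq1/32$, so that
$$
\sigma_{0}(\Gamma)-\frac{E_{*}}{90}\geq\frac{7}{15}\,\sigma_{0}(\Gamma)\geq\frac{7}{480}.
$$
For $\Gamma=\{\pm1\}$, one has $\eta=0$ and all these inequalities are equalities.\qed
\enddemo

\beginsection
$\S6$. Properness of the Height

\par
Put $\kappa_{1}=7/120$ and $\kappa_{0}=7/240$. In view of (2.3), the following theorem proves assertions (1) and (2) of Theorems 1.1 and 1.2.

\proclaim{Theorem 6.1}
Let $g$ be an Einstein metric of unit volume on $M$. Suppose that $p=1$, or that $p=0$ and $g$ is K\"ahler. Then, for every $\epsilon>0$,
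$$
h_{p}(g)\geq(\kappa_{p}-\epsilon)\log\frac{1}{\ell_{0}}-C_{\epsilon},
\tag 6.1
$$
$$
h_{p}(g)\geq c\int_{M}\rho^{-4}\,dv-C.
\tag 6.2
$$
\endproclaim

\demo{Proof}
We claim that there exists $\delta>0$, independent of $g$, such that $F_{p}(r)\geq\kappa_{p}-\epsilon$ for every $\delta$-good $r>\ell_{0}$. Otherwise there is a sequence as in Proposition 4.1 with $F_{p}(r_{i})<\kappa_{p}-\epsilon$. By Propositions 4.1, 5.1 and 5.2, each of the $m\geq1$ summands of $F_{p}(r_{i})$ has lower limit at least $\kappa_{p}$. This is a contradiction.
\par
The remaining $r\in(\ell_{0}/2,1)$ form a set of measure at most $C_{\epsilon}$ by Lemma 4.2, and (4.6) applies to them. Since $T_{p}\geq0$, (6.1) follows from (4.5).
\par
On the other hand, (3.2), (4.3), Proposition 3.1 and $\int_{M}|a_{p}|\,dv\leq C$ give
$$
h_{p}(g)\geq c\int_{M}\rho^{-4}\,dv-C\log\frac{1}{\ell_{0}}-C.
$$
Adding a suitable positive multiple of (6.1) with $\epsilon=\kappa_{p}/2$, we get (6.2).\qed
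\enddemo

\proclaim{Corollary 6.1}
For every $H\in\Bbb R$, the set $\{g\in\Cal E(M);\,h_{1}(g)\leq H\}$ is compact. So is the set of K\"ahler metrics $g\in\Cal E(M)$ with $h_{0}(g)\leq H$.
\endproclaim

\demo{Proof}
By (6.2) and Lemma 2.1 (2), these metrics have uniformly bounded curvature, and their injectivity radius is bounded below. As the volume is $1$, the diameter is bounded. By Cheeger-Gromov compactness and elliptic regularity, any sequence of them subconverges smoothly, modulo diffeomorphisms, to an Einstein metric. Parallel complex structures subconverge as well. Finally, $h_{p}$ is continuous in the $C^{\infty}$-topology, because $\dim\ker\Delta_{p}$ is constant.\qed
\enddemo

\remark{Remark}
The K\"ahler condition is used only in Proposition 5.2. To remove it by this method, one needs a uniform positive lower bound for $\sigma_{0}(\Gamma)-E_{*}/90$ in Proposition 4.1 (2). We do not know such a bound for general Einstein metrics.
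\endremark

\beginsection
$\S7$. $\pmb{K3}$ Surfaces and Enriques Surfaces

\subsubhead
\bf{7.1 An Upper Bound for the Height}\rm
\endsubsubhead
Together with (6.2), the following proves Theorem 1.3 (1).

\proclaim{Theorem 7.1}
If $g$ is Ricci-flat and has unit volume, then $h_{0}(g)\leq C\int_{M}\rho^{-4}dv$.
\endproclaim

\demo{Proof}
Let $d$ be the diameter, and put $T=\max\{1,d^{2}\}$. By Bishop's inequality, $T\leq C\,d^{2}$. Since $W_{0},a_{0}\geq0$, it follows from (3.2) and Lemma 2.2 that
$$
h_{0}\leq C\int_{M}\rho^{-4}dv
+\int_{M}\int_{\rho(x)^{2}}^{T}k_{0}(t,x)\,\frac{dt}{t}\,dv
+\int_{T}^{\infty}\bigl(\Tr\,e^{-t\Delta_{0}}-1\bigr)\frac{dt}{t}.
\tag 7.1
$$
By Li-Yau ([L-Y]), one has $k_{0}(t,x)\leq C/\vol\,B(x,\sqrt{t})$ for all $t>0$, and the first positive eigenvalue is at least $c\,d^{-2}$. In particular $\Tr\,e^{-T\Delta_{0}}\leq C$, and the last term of (7.1) is bounded.
\par
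Apply the Bishop-Gromov inequality at a point whose distance from $x$ is comparable to $s$. This gives the usual linear volume growth
$$
\vol\,B(x,s)\geq c\,\frac{s}{\rho(x)}\,\vol\,B(x,\rho(x))\geq c\,s\,\rho(x)^{3}
\qquad(\rho(x)\leq s\leq\sqrt{T}).
$$
Hence the inner integral in the second term of (7.1) is at most $C\,\rho(x)^{-4}$.\qed
\enddemo

\subsubhead
\bf{7.2 Optimality of the Exponents}\rm
\endsubsubhead
Take a projective family of $K3$ surfaces over a disc, with a fiberwise involution and an invariant polarization, having the following properties. The involution is free on the smooth fibers, and the central fiber has exactly one singular point, a node. Such a family arises from a disc transversal to the discriminant locus in the period domain of Enriques surfaces ([Yo, Proposition 2.2 and $\S4.2$]).
\par
Let $g_{i}$ be the Ricci-flat metrics determined by the polarization, scaled to unit volume, on a sequence of fibers tending to the central one. They converge to its Ricci-flat orbifold metric in the Gromov-Hausdorff sense, and smoothly away from the node ([Ko], [R-Z]). They are invariant under the involution. We denote by $\bar g_{i}$ the induced metrics on the Enriques quotients, again scaled to unit volume. Put $\mu_{i}:=\max|\Rm(g_{i})|$, so that $\mu_{i}\to\infty$.

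\proclaim{Theorem 7.2}
As $i\to\infty$, one has
$$
h_{0}(g_{i})=\Bigl(\frac{7}{480}+o(1)\Bigr)\log\mu_{i},\qquad
h_{1}(\bar g_{i})=\Bigl(\frac{7}{240}+o(1)\Bigr)\log\mu_{i}.
$$
\endproclaim

\demo{Proof}
In this proof the constants may depend on the family. The diameters are bounded, so $\vol\,B(x,s)\geq c\,s^{4}$ for $s\leq1$. By [C-G-T] and [L-Y], we have
$$
\rho\geq c\,\ell,\qquad k_{0}(t,x)\leq C\,t^{-2}\quad(t\leq1),\qquad T_{0}\leq C.
$$
Hence $|L_{0}|\leq C\,\ell^{-4}$ and $|F_{0}|\leq C$. Moreover, dominated convergence replaces Fatou's lemma in Lemma 3.1 and Proposition 4.1. Thus the lower bounds there are actual limits when $p=0$. Case (1) of Proposition 4.1 does not occur.
\par
Consider a sequence of $\delta_{i}$-good scales $r_{i}>\ell_{0}(g_{i})$ with $\delta_{i}\to0$. Each $z_{i}^{j}$ converges to the node, where the volume density is $1/2$. By volume convergence and the monotonicity of $v_{z}$, the corresponding group has order at most $2$. Proposition 5.2 gives $\Gamma=\{\pm1\}$ and $E_{*}=3/2$.
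\par
By the orbifold Gauss-Bonnet formula, the regular part of the central fiber has energy $24-3/2$. So the total energy concentrating at the node is $3/2$, and $m=1$. Therefore $F_{0}(r_{i})\to7/240$, and the same holds along any subsequence. Arguing as for (6.1), now with bounds on both sides, we get
$$
h_{0}(g_{i})=\Bigl(\frac{7}{240}+o(1)\Bigr)\log\frac{1}{\ell_{0}(g_{i})}.
$$
By (2.3), this is the first formula.
\par
On a K\"ahler surface, the nonzero spectrum of $\Delta_{1}$ consists of two copies of that on functions and two copies of that on $(0,2)$-forms. Multiplication by the parallel $(0,2)$-form of the $K3$ cover identifies anti-invariant functions with $(0,2)$-forms on the Enriques surface (cf. [Yo, Lemma 3.1]). Hence $\zeta_{1}$ of the Enriques surface is twice $\zeta_{0}$ of its Riemannian double cover. Since $\zeta_{0}(0)$ is independent of $i$, normalizing the volume changes the height by a constant. Thus $h_{1}(\bar g_{i})=2h_{0}(g_{i})+O(1)$, which gives the second formula.\qed
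\enddemo

\Refs
\widestnumber\no{9999999}

\ref
\no [An1]\by Anderson, M.T.
\paper Short geodesics and gravitational instantons
\jour J. Diff. Geom.\vol 31\yr 1990\pages 265-275
\endref

\ref
\no [An2]\by{---------}
\paper The $L^{2}$ structure of moduli spaces of Einstein metrics on $4$-manifolds
\jour Geom. Funct. Anal.\vol 2\yr 1992\pages 29-89
\endref

\ref
\no [A-P-S]\by Atiyah, M.F., Patodi, V.K., Singer, I.M.
\paper Spectral asymmetry and Riemannian geometry I, II
\jour Math. Proc. Cambridge Philos. Soc.\vol 77, 78\yr 1975\pages 43-69, 405-432
\endref

\ref
\no [B-K-N]\by Bando, S., Kasue, A., Nakajima, H.
\paper On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth
\jour Invent. Math.\vol 97\yr 1989\pages 313-349
\endref

\ref
\no [Bo]\by Borcherds, R.E.
\paper Automorphic forms with singularities on Grassmannians
\jour Invent. Math.\vol 132\yr 1998\pages 491-562
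\endref

\ref
\no [C-C]\by Cheeger, J., Colding, T.H.
\paper Lower bounds on Ricci curvature and the almost rigidity of warped products
\jour Ann. of Math.\vol 144\yr 1996\pages 189-237
\endref

\ref
\no [C-G-T]\by Cheeger, J., Gromov, M., Taylor, M.
\paper Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds
\jour J. Diff. Geom.\vol 17\yr 1982\pages 15-53
\endref

\ref
\no [C-N]\by Cheeger, J., Naber, A.
\paper Regularity of Einstein manifolds and the codimension $4$ conjecture
\jour Ann. of Math.\vol 182\yr 2015\pages 1093-1165
\endref

\ref
\no [C-T]\by Cheeger, J., Tian, G.
\paper Curvature and injectivity radius estimates for Einstein $4$-manifolds
\jour J. Amer. Math. Soc.\vol 19\yr 2006\pages 487-525
\endref

\ref
\no [Ch]\by Chiu, P.
\paper Height of flat tori
\jour Proc. Amer. Math. Soc.\vol 125\yr 1997\pages 723-730
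\endref

\ref
\no [Gi]\by Gilkey, P.B.
\book Invariance Theory, the Heat Equation, and the Atiyah-Singer Index Theorem, second edition
\publ CRC Press\yr 1995
\endref

\ref
\no [Hi]\by Hitchin, N.
\paper Compact four-dimensional Einstein manifolds
\jour J. Diff. Geom.\vol 9\yr 1974\pages 435-441
\endref

\ref
\no [J-T]\by Jorgenson, J., Todorov, A.
\paper A conjectured analogue of Dedekind's eta function for $K3$ surfaces
\jour Math. Res. Lett.\vol 2\yr 1995\pages 359-376
\endref

\ref
\no [Ko]\by Kobayashi, R.
\paper Moduli of Einstein metrics on a $K3$ surface and degeneration of type I
\jour Adv. Stud. Pure Math.\vol 18-II\yr 1990\pages 257-311
\endref

\ref
\no [L-Y]\by Li, P., Yau, S.-T.
\paper On the parabolic kernel of the Schr\"odinger operator
\jour Acta Math.\vol 156\yr 1986\pages 153-201
\endref

\ref
\no [L-W-Z]\by Li, Y., Wu, Y., Zhou, J.
\paper Shortest closed geodesics on three-dimensional isospectral manifolds
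\jour arXiv:2609.28380\yr 2026
\endref

\ref
\no [Li]\by Lisca, P.
\paper Symplectic fillings and positive scalar curvature
\jour Geom. Topol.\vol 2\yr 1998\pages 103-116
\endref

\ref
\no [M-Y]\by Ma, S., Yoshikawa, K.-I.
\paper $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV
\jour Compositio Math.\vol 156\yr 2020\pages 1965-2019
\endref

\ref
\no [O-O]\by Ohta, H., Ono, K.
\paper Simple singularities and topology of symplectically filling $4$-manifold
\jour Comment. Math. Helv.\vol 74\yr 1999\pages 575-590
\endref

\ref
\no [O-P-S]\by Osgood, B., Phillips, R., Sarnak, P.
\paper Compact isospectral sets of surfaces
\jour J. Funct. Anal.\vol 80\yr 1988\pages 212-234
\endref

\ref
\no [R-Z]\by Rong, X., Zhang, Y.
\paper Continuity of extremal transitions and flops for Calabi-Yau manifolds
\jour J. Diff. Geom.\vol 89\yr 2011\pages 233-269
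\endref

\ref
\no [Sh]\by Sher, D.A.
\paper Conic degeneration and the determinant of the Laplacian
\jour J. Anal. Math.\vol 126\yr 2015\pages 175-226
\endref

\ref
\no [S-Z]\by Sun, S., Zhang, R.
\paper Collapsing geometry of hyperk\"ahler $4$-manifolds and applications
\jour Acta Math.\vol 232\yr 2024\pages 325-424
\endref

\ref
\no [Wo]\by Wolpert, S.A.
\paper Asymptotics of the spectrum and the Selberg zeta function on the space of Riemann surfaces
\jour Comm. Math. Phys.\vol 112\yr 1987\pages 283-315
\endref

\ref
\no [Ya]\by Yan, H.
\paper The order-two case of the Bando-Kasue-Nakajima conjecture
\jour arXiv:2612.35439\yr 2026
\endref

\ref
\no [Yo]\by Yoshikawa, K.-I.
\paper $K3$ surfaces with involution and analytic torsion
\jour arXiv preprint\yr 1998
\endref

\endRefs
\enddocument
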